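\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cay}{Cay}
\let\phi\varphi
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\V}{\mathsf V}
\newcommand{\E}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\onto}{\twoheadrightarrow}

\title{Torsion groups without fixed price}
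\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Gaboriau's fixed price problem has a negative answer among torsion groups. For every $c$ there is a finitely generated, residually finite torsion group of cost one whose Bernoulli action has cost at least $c$. In particular, fixed price can fail in the absence of free subgroups. The main step is a lower bound on the cost of Bernoulli actions which survives an infinite sequence of Dehn fillings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be an infinite finitely generated group. The \textbf{cost} of a free probability measure preserving (pmp) action of $\Gamma$ is the infimum of half the average degree, taken over measurable graphs whose connected components are the orbits. Write $\cost(\Gamma)$ for the infimum of the costs of all free pmp actions, and $\cost^*(\Gamma)$ for the cost of the Bernoulli action on $[0,1]^\Gamma$. By Ab\'ert and Weiss \cite{AW}, no free action costs more than $\cost^*(\Gamma)$. The group has \textbf{fixed price} if $\cost(\Gamma)=\cost^*(\Gamma)$.

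Gaboriau \cite{Gab00} asked whether every group has fixed price. A counterexample was recently given by OpenAI \cite{OAI}: it is an amalgam of a free group with a direct product. One might hope that such examples depend on free subgroups, or on an action on a tree or a hyperbolic space. Torsion groups are the natural test. Their cost can exceed one, by L\"uck and Osin \cite{LO}, but that lower bound comes from the first $\ell^2$-Betti number and so cannot tell two actions apart. We prove that fixed price fails for torsion groups, and by an arbitrarily large amount.

\begin{theorem}[see Section \ref{sec:conclusion}]\label{thm:main}
For every $c>1$ there are continuum many finitely generated, residually finite torsion groups $\Gamma$ with
\[
\cost(\Gamma)=1\qquad\text{and}\qquad\cost^*(\Gamma)\geq c.
\]
\end{theorem}

These groups have no nontrivial free subgroups, fix a point whenever they act on a tree, and have no loxodromic element in any action on a hyperbolic space. Their first $\ell^2$-Betti number is zero, by \cite{Gab02}.

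We start with a version $G_0$ of the Rips construction \cite{Rips}, and kill a large power of each element in turn, as in the periodic quotients of Gromov, Olshanskii \cite{Ol} and Delzant \cite{Del}. The limit keeps an infinite finitely generated normal subgroup of infinite index, so it has cost one by a theorem of Gaboriau. The difficulty is the lower bound. For $\ell^2$-Betti numbers, linear algebra shows that imposing a relation $g^N=1$ loses at most about $1/N$. This argument does not apply to cost, since a generating set of a quotient need not lift to a generating set. We prove the following substitute.

\begin{theorem}[see Section \ref{sec:conclusion}]\label{thm:tower}
For every $c>1$ there is a sequence of hyperbolic groups $G_0\onto G_1\onto\cdots$, each obtained from the preceding one by killing a power of a single element, such that the direct limit is a torsion group of cost one and $\cost^*(G_n)\geq c$ for every $n$.
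\end{theorem}

The proof is variational. A cheap graphing gives a connected labelled graph which is a factor of iid and has few branch points. We assign to such a graph an energy: its total length, minus a reward for the relators that close up in it. The rewards are tuned so that completing an almost closed relator lowers the energy, and so does cutting open a relator along a long unbranched arc. Near the infimum of the energy, all almost closed relators can then be completed while adding very few branch points. The resulting graph must be the whole Cayley graph, which has too many branch points.

Several ingredients have a long history. Folding is due to Stallings \cite{Sta}. Shortening a labelled graph across a relator is the method of Arzhantseva and Olshanskii \cite{AO}, and weights which make the attachment of a relator profitable appear in the perimeter method of McCammond and Wise \cite{MW}. Our contribution is an energy which handles infinitely many scales at once in the measured setting.

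\medskip\noindent
\textbf{Additional motivation.}
Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} proved fixed price one in higher rank by taking a limit of Voronoi tessellations. Related ideas give fixed price one for products \cite{Khe} and the general criterion of Slutsky \cite{Slu}. Jard\'on-S\'anchez, Mellick, Poulin and Wr\'obel \cite{JMPW} examined which part of this method holds in general, and showed that all limits of finite invariant random equivalence relations are amenable precisely for exact groups. The same circle of ideas restricts what a factor of iid can do. Sparse factors of iid are approximately hyperfinite on exact groups, by Fr\k{a}czyk \cite{Fra}; see also Cs\'oka, Mester and Pete \cite{CMP}. We use a restriction of this kind to bound cost from below. Since we need constants that are uniform in $n$, we replace exactness by a second moment estimate which is checked in one fixed quotient of all the $G_n$.

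The orders of elements in our groups are unbounded. We do not settle whether free Burnside groups have fixed price, a question raised in \cite{DS}. We return to it in Section \ref{sec:questions}.

\section{Preliminaries}

All groups come with a finite generating set $S$, word length $|\cdot|$ and left-invariant word metric $d$. We write the Bernoulli action of an infinite group on $(\Omega,\mu)$ on the right. It is essentially free and mixing. Null sets are ignored.

\subsection{Bernoulli actions}

The following is a standard form of the upper semicontinuity of cost; compare \cite[Section 10]{Kec}.

\begin{lemma}\label{lem:semi}
Let $\Gamma$ be the infinite direct limit of $G_0\onto G_1\onto\cdots$, and suppose $\cost^*(\Gamma)<c$. For all large $n$, the Bernoulli orbit relation of $G_n$ is generated by finitely many partial maps $\omega\mapsto\omega w_i$, $\omega\in\Omega_i$, where the $w_i$ are nonempty words and $\sum_i\mu(\Omega_i)<c$.
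\end{lemma}

\begin{proof}
Take a countable generating family of such maps for $\Gamma$, of total measure less than $c$. For $s\in S$, let $\Omega_s'$ be the set of $\omega$ which are not joined to $\omega s$ in at most $r$ steps by the first $r$ maps and their inverses. For large $r$,
\[
\sum_{i\leq r}\mu(\Omega_i)+\sum_{s\in S}\mu(\Omega'_s)<c.
\]
This persists when $\Omega_1,\dots,\Omega_r$ are replaced by close enough sets that depend on finitely many coordinates. The first $r$ maps, together with $\omega\mapsto\omega s$ on each $\Omega'_s$, generate the orbit relation. This construction and the measures of these sets depend only on which equalities hold among a finite set of words. For large $n$, the same equalities hold in $G_n$ and in $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $\phi\colon\Gamma\to T$ be a homomorphism, and let $\sigma$ be the Koopman representation of $\Gamma$ on $L^2_0(\Omega)$. For $g_1,\dots,g_q\in\Gamma$ we have $\|\sum_i\sigma(g_i)\|\leq\|\sum_i\lambda_T(\phi(g_i))\|$.
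\end{lemma}

\begin{proof}
The representation $\sigma$ is contained in a multiple of $\lambda_\Gamma$. For $a=\sum_ig_i$, the norm of $\lambda_\Gamma(a)$ is the limit of the $2j$-th roots of the coefficient of the identity in $(a^*a)^j$. Applying $\phi$ does not decrease these coefficients.
\end{proof}

\begin{theorem}[Gaboriau {\cite[Theorem 3.4]{Gab02b}}]\label{thm:normal}
A countable group with an infinite, finitely generated normal subgroup of infinite index has cost one.
\end{theorem}

\subsection{Labelled and measured graphs}\label{sec:graphs}

An \textbf{$S$-graph} is a graph with oriented edges labelled by elements of $S$. Each path reads a word in $S^{\pm1}$. The graph is \textbf{folded} if every word is read by at most one path from each vertex. \textbf{Folding} a graph means identifying vertices joined by a path with freely trivial label, and then identifying edges with the same origin and label. An \textbf{arc} is a reduced path whose interior vertices have degree two. A connected folded $S$-graph is a \textbf{graph over $\Gamma$} if the label of every closed path is trivial in $\Gamma$.

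A \textbf{family} is a standard Borel space $I$ with a Borel map $\pi\colon I\to\Omega$ such that
\[
|I|:=\int\#\pi^{-1}(\omega)\,d\mu(\omega)<\infty.
\]
A \textbf{measured graph} is a Borel $S$-graph $Y$ with a Borel label preserving map $\pi$ to the Schreier graph of $\Omega$, whose vertex set $\V(Y)$ and edge set $\E(Y)$ are families. Edges and paths are located at the image of their initial vertex. By the Mass Transport Principle, any other measurable choice of location in the same orbit gives the same measure, so double counting is valid for families. We call $Y$ \textbf{connected} if the preimage of almost every orbit is nonempty and connected. These preimages are then infinite, and they are graphs over $\Gamma$ when $Y$ is folded.

We use von Neumann dimension over $L^\infty(\Omega)\rtimes\Gamma$; see \cite{Gab02} and \cite[Chapter 8]{Luck}. The square summable chains on a family $I$ form a Hilbert module of dimension $|I|$. Suppose that each element of $I$ is measurably assigned a finite chain on a family $J$, over the same orbit. This assignment is bounded on an exhausting sequence of subfamilies of $I$, so it defines an affiliated operator. The rank--nullity formula holds for such operators.

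For a family $\cC$ of closed paths in $Y$, let $\rk\cC$ be the dimension of the closed span of the corresponding $1$-chains. Then $\rk$ is subadditive and $\rk\cC\leq|\cC|$. Moreover, $\rk\cC\leq\rk\cC'$ if each member of $\cC$ is a finite linear combination of members of $\cC'$.

\subsection{Hyperbolic groups and Dehn filling}\label{sec:hyp}

Let $G$ be a nonelementary hyperbolic group and let $g\in G$ have infinite order. There is $\tau\in(0,1]$ such that $|g^j|\geq\tau|j|$ for all $j$. The element $g$ lies in a unique maximal virtually cyclic subgroup $E$. After replacing $g$ by a power, we assume that $\gen g$ is normal in $E$. Then $E$ is the normalizer of $\gen{g^N}$ for every $N\geq1$. For each $R$, the intersections of the $R$-neighbourhoods of two distinct left cosets of $E$ have uniformly bounded diameter.

A path in $\Cay(G)$ is a \textbf{$K$-path} if every subpath has length at most $K$ times the distance between its endpoints. For $K\geq 1$, the Morse lemma provides constants $1\leq C_0\leq C_1\leq C_2$, depending only on $(G,K,g)$, such that the following hold for $g$ and for $g^{-1}$.
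\begin{enumerate}[(M1)]
\item For every $R$ there is an integer $R'$ such that a $K$-path passing within $R$ of $u$ and of $ug^j$ passes within $C_0$ of $ug^l$ whenever $R'\leq l\leq j-R'$.
\item For $i=0,1$, a $K$-path whose endpoints are within $C_i$ of $u$ and $ug^j$, where $j\geq0$, is at Hausdorff distance at most $C_{i+1}$ from $\{ug^l:0\leq l\leq j\}$.
\end{enumerate}

\begin{theorem}\label{thm:filling}
Let $\cN$ be the normal closure of $g^N$ in $G$.
\begin{enumerate}[(i)]
\item (Osin \cite[Theorem 1.1]{Osin}) For all large $N$, the group $G/\cN$ is hyperbolic, $\cN\cap E=\gen{g^N}$, and $\cN$ misses any prescribed finite subset of $G\setminus\{1\}$.
\item (Olshanskii \cite[Lemmas 4.1 and 6.6]{Ol}) For every $\gamma>0$ there is $R$ such that the following holds for all large $N$. Every geodesic joining distinct points of a coset of $\cN$ passes within $R$ of some $u$ and then within $R$ of $ug^j$, where $|j|\geq(1-\gamma)N$.
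\item (Wise's malnormal special quotient theorem; see \cite{AGM}) If $G$ is virtually compact special, then so is $G/\cN$ for all large $N$ divisible by an integer depending on $G$ and $g$.
\end{enumerate}
\end{theorem}

Applying (ii) with $\gamma/2$ and then (M1), we may take $R=C_0$ and $|j|=\lceil(1-\gamma)N\rceil$ in (ii). We will use it in this form. Part (iii) is needed only for residual finiteness.

\section{A Rips group with thin relators}\label{sec:rips}

In this section we construct $G_0$. The relators are arranged so that a sparse factor of iid set of relators cannot overlap heavily, either in $G_0$ or in any of the quotients used later.

\subsection{The presentation}

Fix a nonamenable $2$-generated torsion group $B$, for instance the free Burnside group $B(2,665)$ \cite{Adian}. Put $\theta=10^{-5}$ and define $\eta>0$ by $13\eta^2=\theta$. By Kesten's theorem, some power of the simple random walk operator of $B$ has norm at most $\eta$. Listing its terms, with repetitions, gives arbitrarily large $q$ and elements $d_1,\dots,d_q\in B$ with
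\begin{equation}\label{eq:gap}
\Big\|\sum_{i=1}^q\lambda_B(d_i)\Big\|\leq\eta q.
\end{equation}
Fix such a $q\geq1000$ for which $\ZZ/q^2\ZZ$ has at least $12q$ units. Set
\[
\delta=\eta^2q,\qquad A=\{a_i,b_i,c_i:1\leq i\leq q\},\qquad S=A\cup\{t_1,t_2\}.
\]

Call the words $a_ib_jc_i$ \textbf{blocks}, and enumerate them as $(U_l)_{l\in\ZZ/q^2\ZZ}$. To each of the $12q$ pairs $f=(t,s)\in\{t_1^{\pm1},t_2^{\pm1}\}\times A$ assign a different unit $e_f$. Define
\[
W_f=U_{l_f}U_{l_f+e_f}\cdots U_{l_f+(q^2-1)e_f},\qquad r_f=tst^{-1}s^{-1}W_f,
\]
where $l_f$ is chosen so that $W_f$ does not begin with $s$. Each $r_f$ is cyclically reduced of length $L=3q^2+4$, and contains every block once. Let
\[
G_0=\langle\, S\mid r_f\text{ for all }f\,\rangle.
\]
The subgroup $\gen A$ is normal in $G_0$.

A word of length $21$ occurs at most once in the cyclic words $r_f^{\pm1}$. Indeed, an occurrence contains nine consecutive letters of $W_f^{\pm1}$, and hence two consecutive blocks or their inverses. These determine $e_f$ and the position. The presentation therefore satisfies $C'(21/L)$. So $G_0$ is hyperbolic, and it is virtually compact special by \cite{Wise,Agol}. By Greendlinger's lemma \cite[Theorem V.4.4]{LS}, every nonempty reduced word which is trivial in $G_0$ contains a subword of length more than $L-63$ of a cyclic word $r_f^{\pm1}$.

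Define $\phi\colon G_0\to B\times B$ by
\[
\phi(a_i)=(d_i,1),\qquad\phi(b_i)=(1,1),\qquad\phi(c_i)=(d_i^{-1},1),
\]
and by sending $t_1,t_2$ to the generators of the second factor. This kills every block and every commutator $tst^{-1}s^{-1}$, so it is well defined. Let $T$ be the image, generated by $\phi(S)$. It is a nonamenable torsion group.

Call a word \textbf{straight} if its image is a geodesic word of $T$. Since $T$ is infinite, there is an infinite straight word. The image of a prefix of $r_f$ has length at most two, so a straight subword of a cyclic word $r_f^{\pm1}$ has length at most four.

\subsection{Sparse sets of relators cover many edges}

A \textbf{$0$-cell} of an $S$-graph is a closed path reading some $r_f$. The next proposition is the quantitative property of Bernoulli actions on which the paper rests.

\begin{proposition}\label{prop:thin}
Let $\Gamma$ be a quotient of $G_0$ through which $\phi$ factors, and let $Y$ be a folded measured graph for the Bernoulli action of $\Gamma$. If $\cA$ is a measurable set of $0$-cells with $|\cA|\leq\delta$, then the set of edges lying on members of $\cA$ has measure at least $|\cA|/\theta$.
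\end{proposition}

\begin{proof}
First let $Y$ be the Schreier graph of $\Omega$. Then $\cA$ is given by sets $\Omega_f\subseteq\Omega$ of initial points, with $\alpha:=|\cA|=\sum_f\mu(\Omega_f)$. Let $p_{fij}$ be the prefix of $r_f$ which precedes the letter $b_j$ of the block $a_ib_jc_i$, so that $\phi(p_{fij})=(d_i,1)$. The number of times the cells of $\cA$ traverse the $b_j$-edge starting at $\omega$, as part of a block, is
\[
X_j(\omega)=\sum_f\sum_{i=1}^q\mathbf 1_{\Omega_f}(\omega p_{fij}^{-1}).
\]
Its mean is $q\alpha$. By Lemma \ref{lem:norm}, \eqref{eq:gap} and the Cauchy--Schwarz inequality,
\[
\|X_j-q\alpha\|_2\leq\eta q\sum_f\mu(\Omega_f)^{1/2}\leq\eta q\,(12q\alpha)^{1/2}.
\]
As $\alpha\leq\eta^2q$, this gives $\|X_j\|_2^2\leq q^2\alpha^2+12\eta^2q^3\alpha\leq\theta q^3\alpha$. Hence $\mu(X_j>0)\geq\alpha/(\theta q)$. Summing over $j$ proves the claim in this case.

In general, let $\cA_h$ be the set of $0$-cells of the Schreier graph with at least $h$ lifts in $\cA$. Since $Y$ is folded, distinct lifts use distinct edges at each position. So an edge on a member of $\cA_h$ has at least $h$ preimages on members of $\cA$. Apply the first case to each $\cA_h$ and sum over $h\geq1$.
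\end{proof}

\section{Periodic quotients and tame graphs}\label{sec:tower}

This section contains no measure theory. We construct the groups $G_k$ and prove two facts about graphs over them. A graph in which no relator is almost closed embeds in the Cayley graph (Proposition \ref{prop:tame}). The closed relators of a given rank $k\geq1$ overlap with multiplicity bounded independently of their length (Lemma \ref{lem:cells}).

\subsection{The sequence of quotients}\label{sec:constants}

Let $G_{-1}$ be the free group on $S$, with a fixed enumeration of its elements. Put $K_{-1}=1$ and $K_0=L+1$.

Let $k\geq1$. Suppose we have a constant $K_{k-1}$ and a hyperbolic, virtually compact special quotient $G_{k-1}$ of $G_0$ through which $\phi$ factors. This group is nonelementary and residually finite. Choose a homomorphism $\psi_{k-1}$ from it to a finite group, injective on the ball of radius $k$. Take the first element of the enumeration which has infinite order in $G_{k-1}$, and let $E_k$ be its maximal virtually cyclic subgroup. Let $g_k$ be a positive power of this element which is killed by $\phi,\psi_0,\dots,\psi_{k-1}$ and generates a normal subgroup of $E_k$. All these homomorphisms will then factor through $G_k$.

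When $k$ is fixed we abbreviate $G=G_{k-1}$, $K=K_{k-1}$, $g=g_k$, $E=E_k$, and drop the index $k$ from the constants below. We write $O(1)$ for quantities bounded in terms of $(G,K,g)$. Let $\tau,C_0,C_1,C_2$ be as in Section \ref{sec:hyp}. Let $\beta$ be the size of the ball of radius $C_2$ in $G$, and let $\iota=[E:\gen g]$. Put
\begin{equation}\label{eq:kappa}
\kappa_k=\frac{2^{-k-2}\,\tau}{100\beta^2\iota},\qquad\gamma_k=\frac{\kappa_k\tau}{5|g|},\qquad\gamma_k'=\frac{\gamma_k\tau}{4|g|}.
\end{equation}
Only now do we choose the exponent $N=N_k$. Define
\begin{gather*}
G_k=G/\langle\!\langle g^N\rangle\!\rangle,\qquad K_k=(2N|g|+1)K,\qquad\cH_k=\{u\gen{g^N}u^{-1}:u\in G,\ |u|\leq C_1\},\\
\ell_k=\lfloor2\gamma N|g|\rfloor,\qquad m_k=\lceil2\kappa\beta\iota N\rceil+2.
\end{gather*}
We take $N$ so that Theorem \ref{thm:filling} applies, with parameter $\gamma'$ in part (ii), and so that the finite groups $E_j/\gen{g_j^{N_j}}$, $1\leq j\leq k$, inject into $G_k$. We also take it large enough for the finitely many estimates in this section that are asserted for large $N$. These involve only data that have already been chosen. In particular,
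\begin{equation}\label{eq:large}
\kappa\tau N/2\geq\ell_k+1,\qquad m_k\leq3\kappa\beta\iota N,
\end{equation}
and $m_k$ exceeds $L$ and $2K_{j-1}N_j|g_j|$ for all $1\leq j<k$. Since $\#\cH_k\leq\beta$, we have
\begin{equation}\label{eq:sum}
\sum_{k\geq1}\kappa_k\,\#\cH_k\leq\tfrac12.
\end{equation}

Let $\cN_k$ be the kernel of $G_{k-1}\to G_k$, for $k\geq0$.

\subsection{Undistorted geodesics}

Call a geodesic of $\Cay(G_{-1})$ \textbf{clean} if it has no subpath of length $L-130$ reading a subword of a cyclic word $r_f^{\pm1}$. For $k\geq1$, choose $\Delta$ so that the geodesic triangles of $G=G_{k-1}$ are $\Delta$-thin. A geodesic of $\Cay(G)$ is \textbf{clean} if there is no $u$ such that it passes within $C_1+\Delta$ of $u$ and then within $C_1+\Delta$ of $ug^{j}$, where $|j|=\lceil(1-\gamma)N\rceil$.

\begin{lemma}\label{lem:clean}
Let $k\geq0$. If $[x,y]$ is a clean geodesic of $\Cay(G_{k-1})$, then
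\[
d(x,y)\leq\frac{K_k}{K_{k-1}}\,d(x,\cN_ky).
\]
\end{lemma}

\begin{proof}
Put $J=K_k/K_{k-1}-1$. We claim that for each $z\in\cN_ky$ other than $y$ there is $h\in\cN_k$ with
\begin{equation}\label{eq:descent}
d(hz,[x,y])\leq d(z,[x,y])-1\qquad\text{and}\qquad d(x,hz)\leq d(x,z)+J.
\end{equation}
Granting this, start with a point $z\in\cN_ky$ closest to $x$. We reach $y$ after at most $d(x,z)$ steps, and the lemma follows.

Suppose $k=0$, so that $J=L$. Let $o$ be the median of $x,y,z$. By Greendlinger's lemma, $[z,y]$ has a subpath $[a,b]$ of length more than $L-63$ reading a prefix of a cyclic permutation $r$ of some $r_f^{\pm1}$. Set $h=ara^{-1}$, so that $d(ha,b)<63$. Since $[o,y]$ is clean, more than $67$ edges of $[a,b]$ lie in $[z,o]$. Therefore
\[
d(hz,[x,y])\leq d(z,a)+63+d(b,[x,y])\leq d(z,o)-4.
\]
Also $d(x,hz)\leq d(x,a)+L+d(a,z)=d(x,z)+L$.

Suppose $k\geq1$, so that $J=2N|g|$. Let $o\in[z,y]$ be the internal point of the triangle $xyz$. Then $d(z,o)\leq d(z,[x,y])$, and the segments $[z,o]$ and $[o,y]$ fellow travel with subsegments of $[z,x]$ and $[x,y]$ at distance $\Delta$. Put $j'=\lceil(1-\gamma')N\rceil$ and $i=j'-\lceil(1-\gamma)N\rceil$. By Theorem \ref{thm:filling}(ii) and (M2), after possibly inverting $g$, there are $u\in G$ and points $a,a',b$, in this order on $[z,y]$, within $C_1$ of $u$, $ug^i$, $ug^{j'}$.

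If $a'$ were in $[o,y]$, then $[x,y]$ would not be clean. So $[a,a']\subseteq[z,o]$. Whichever side of $o$ contains $b$, we obtain
\[
d(z,a)+d(b,[x,y])\leq d(z,o)-\tau i+O(1).
\]
For $h=ug^Nu^{-1}$ we have $d(ha,b)\leq\gamma'N|g|+O(1)$. Thus
\[
d(hz,[x,y])\leq d(z,[x,y])-\tau(\gamma-\gamma')N+\gamma'N|g|+O(1)\leq d(z,[x,y])-\tfrac12\tau\gamma N+O(1).
\]
Since $a$ is within $\Delta$ of $[z,x]$, also $d(x,hz)\leq d(x,z)+N|g|+O(1)$. This gives \eqref{eq:descent} for large $N$.
\end{proof}

\subsection{Tame graphs}

For the rest of the section fix $n$ and let $0\leq k\leq n$.

\begin{definition}
A folded $S$-graph is \textbf{$k$-tame} if, whenever a path has label representing $w\in G_k$, there is a path with the same endpoints, of length at most $K_k|w|$, whose label also represents $w$.
\end{definition}

With the same definition, every folded graph is $(-1)$-tame. Suppose $Z$ is a $(k-1)$-tame graph over $G_n$, with a base vertex. The paths from this vertex trace out a connected subgraph $\widetilde Z\subseteq\Cay(G_{k-1})$, and the closed paths give a subgroup $D\leq G_{k-1}$. By tameness, a path with trivial label in $G_{k-1}$ is closed. So $Z=D\backslash\widetilde Z$, and the geodesics of the graph $\widetilde Z$ are $K_{k-1}$-paths. For $k\geq1$, the group $D$ dies in $G_n$ whereas $E/\gen{g^N}$ injects. Hence
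\begin{equation}\label{eq:stab}
D\cap uEu^{-1}\subseteq u\gen{g^N}u^{-1}\qquad\text{for all }u\in G.
\end{equation}

\begin{definition}
Let $Y$ be an $S$-graph and $k\geq1$. A \textbf{$k$-loop} is a closed path whose label is conjugate in $G_{k-1}$ to $g^{\pm N}$. A pair $(v,H)\in\V(Y)\times\cH_k$ is \textbf{occupied} if the label of some closed path at $v$ generates $H$. Such a path is a \textbf{witness} for the pair. We write $O_k(Y)$ for the set of occupied pairs.

A \textbf{$k$-gap} is a pair $(p,w)$, where $p$ is a path in $Y$ of length at most $2KN|g|$ and $w$ is a nonempty word of length at most $\ell_k$, with the following property. Joining the end of $p$ to its start by a new arc labelled $w$ produces a $k$-loop, whose cyclic rotations witness at least $\tau N/2$ distinct pairs $(v,H)\notin O_k(Y)$ with $v$ on $p$.
\end{definition}

By a $0$-loop we mean a $0$-cell. A \textbf{hair} is a new finite path, labelled by a straight word or by a single letter, which is attached to a graph at one end in such a way that the graph stays folded. Hairs will be used in the last step of the proof.

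\begin{proposition}\label{prop:tame}
Let $Y$ be a graph over $G_n$. Assume that every path of length $L-140$ reading a subword of a cyclic word $r_f$ lies on a $0$-cell, and that there are no $j$-gaps for $1\leq j\leq k$. Then:
\begin{enumerate}[(i)]
\item $Y$ is $k$-tame, and so is any graph obtained from $Y$ by attaching a hair.
\item A closed path of $Y$ whose label is trivial in $G_k$ is, as a $1$-chain, an integer combination of $j$-loops with $j\leq k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z$ be $Y$ with at most one hair. We induct on $k$, both statements being clear for $k=-1$. So $Z=D\backslash\widetilde Z$ as above. Let $D_0\leq D\cap\cN_k$ be generated by those elements of $D$ which are conjugate to some $r_f$ if $k=0$, or to $g^N$ if $k\geq1$.

Lift a path of $Z$ to a path from $x$ to $y_0$ in $\widetilde Z$, and choose $y\in D_0y_0$ with $d(x,y)$ minimal. It suffices to prove that $[x,y]$ is clean. Indeed, Lemma \ref{lem:clean} then shows that a geodesic of $\widetilde Z$ from $x$ to $y$ projects to a path as required in (i). For (ii), take $x=1$ and $y_0\in D\cap\cN_k$. The lemma gives $y=1$, so $y_0\in D_0$. The closed path is then a combination of $k$-loops and a closed path with trivial label in $G_{k-1}$, to which induction applies.

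Suppose that $[x,y]$ is not clean. Note that a geodesic of $\widetilde Z$ can run through lifts of the hair only in an initial and a terminal segment.

Let $k=0$. Then $[x,y]\subseteq\widetilde Z$ contains $L-130$ consecutive letters of a relator. At most four letters at each end lie in lifts of the hair, so by assumption $L-140$ of them lie on a $0$-cell. Going around the other side of this cell gives a point of $D_0y$ closer to $x$, a contradiction.

Let $k\geq1$. After possibly inverting $g$, the geodesic $[x,y]$ passes within $O(1)$ of $u$ and then of $ug^j$, where $j=\lceil(1-\gamma)N\rceil$. Put $h=ug^Nu^{-1}$. For large $N$,
\[
d(x,h^{-1}y)\leq d(x,u)+d(ug^N,ug^j)+d(ug^j,y)\leq d(x,y)-\tau j+\gamma N|g|+O(1)<d(x,y).
\]
So $h\notin D$. We now find a $k$-gap, which is a contradiction.

A geodesic of $\widetilde Z$ from $x$ to $y$ is at Hausdorff distance $O(1)$ from $[x,y]$. By (M1) and (M2), it has a subpath $p$, suitably oriented, which lies within $C_1$ of $\{ug^l:0\leq l\leq N\}$ and whose endpoints $x_1,y_1$ are within $O(1)$ of $u$ and $ug^j$. Since $\phi(g)=1$, the image of $p$ in $T$ has diameter at most $2C_1$. After deleting at most $2C_1$ edges at each end, $p$ therefore projects into $Y$.

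For large $N$, the length of $p$ is between $\tau N/2$ and $2KN|g|$. Also $d(y_1,hx_1)\leq\gamma N|g|+O(1)$, so $y_1^{-1}hx_1$ is represented by a nonempty word $w$ of length at most $\ell_k$. For each vertex $z$ of $p$, the loop $pw$ witnesses the pair $(Dz,z^{-1}\gen hz)$. Its second entry belongs to $\cH_k$, and it is not occupied in $Y$ because $h\notin D$.

It remains to see that these pairs are distinct. If $z$ and $z'$ give the same pair, then $z'z^{-1}$ lies in $D$ and normalizes $\gen h$. By \eqref{eq:stab} it equals $h^i$ for some $i$. As $z,z'$ are within $C_1$ of $ug^l,ug^{l'}$ with $0\leq l,l'\leq N$, we have $\tau|iN+l-l'|\leq2C_1$. Thus $|i|\leq1$ for large $N$, and $h\notin D$ forces $i=0$.
\end{proof}

\subsection{Cells of positive rank}

Let $k\geq1$ and let $Y=D\backslash\widetilde Y$ be an infinite $(k-1)$-tame graph over $G_n$. A \textbf{$k$-cell} of $Y$ is a $D$-conjugacy class of subgroups of $D$ of the form $\gen h$, with $h=ug^Nu^{-1}$. Each $k$-loop, and each pair in $O_k(Y)$, belongs to a unique $k$-cell.

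The occupied pairs of the cell of $\gen h$ come from the vertices $x\in\widetilde Y$ within $C_1$ of $uE$. Given such an $x$, choose the coset representative $u$ within $C_1$ of it. A geodesic of $\widetilde Y$ from $x$ to $hx$ projects to a reduced witness for the pair, which we call a \textbf{taut loop}. For large $N$ its length is at most $2KN|g|$. By (M2), its lift lies within $C_2$ of $\{ug^l:0\leq l\leq N\}$. For each cell we choose one taut loop, and call its cyclic reduction the \textbf{basic loop} of the cell. Part (i) below shows that this is possible.

\begin{lemma}\label{lem:cells}
The following hold.
\begin{enumerate}[(i)]
\item Each $k$-cell has at least one and at most $\beta\iota N$ occupied pairs.
\item The basic $k$-loops have length at least $\tau N/2$, and together they visit any vertex at most $2\beta$ times.
\item Let $\alpha$ be an arc of length $m_k$ in a basic $k$-loop. This loop traverses $\alpha$ exactly once. No edge of $\alpha$ lies on another basic $k$-loop, or on a taut loop of another $k$-cell based outside the interior of $\alpha$.
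\end{enumerate}
\end{lemma}

\begin{proof}
(i) For large $i$, a geodesic of $\widetilde Y$ from $h^{-i}$ to $h^i$ passes within $C_0$ of $u$, by (M1). This gives an occupied pair. The $C_1$-neighbourhood of $uE$ consists of at most $\beta\iota N$ orbits of $\gen h$, which gives the upper bound.

For the other parts, we first show that there is $P=O(1)$ such that no path of length more than $P$ is traversed by taut loops of two different cells, or twice by one taut loop. Such a path lifts to a common subpath of one lifted loop and a $D$-translate of the other. If the two associated cosets of $E$ differ, its length is $O(1)$ by the bounded intersection property. Otherwise the cells coincide, and in the case of a single loop \eqref{eq:stab} shows that the translation is by $h^i$ with $i\neq0$. The subpath is then within $C_2$ of both $\{ug^l:0\leq l\leq N\}$ and $\{ug^l:iN\leq l\leq(i+1)N\}$. So it again has length $O(1)$.

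(ii) Cyclic reduction removes at most $2P$ edges, so a basic loop has length at least $\tau N-O(1)$. Fix $z\in\widetilde Y$. Visits to the vertex $Dz$ correspond to $D$-translates of the chosen lifted loops that pass through $z$. Each determines a coset of $E$ within $C_2$ of $z$, and there are at most $\beta$ such cosets. The coset determines the cell, and by \eqref{eq:stab} it determines the translate up to a power of the corresponding $h$. For large $N$, at most two of these translates contain $z$.

(iii) A cyclically reduced loop containing an edge of $\alpha$ traverses all of $\alpha$. So does a reduced loop based outside the interior of $\alpha$. If a basic loop traverses $\alpha$, then its taut loop traverses at least half of $\alpha$ without interruption, the only possible interruption being at the base point. Two such traversals are each cut at most once, so they share a subpath of length at least $m_k/3$. This exceeds $P$ for large $N$, and (iii) follows.
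\end{proof}

\section{The cost of the Bernoulli action}\label{sec:energy}

We now fix $n$ and work with measured graphs for the Bernoulli action of $G_n$. A graphing of cost less than $1+\delta$ gives what we call a configuration, and we show that there are none. We take a configuration of nearly minimal energy and remove its gaps one rank at a time. Lemma \ref{lem:slack} shows that there is room to add loops, and Lemma \ref{lem:saturate} shows that very few need to be added.

\subsection{Configurations and their energy}

\begin{definition}
A \textbf{configuration} $(Y,\cC)$ consists of a connected folded measured graph $Y$, a measurable set $\cC_0$ of $0$-cells, and families $\cC_k$ of $k$-loops for $1\leq k\leq n$. Writing $\cC$ for their union, we require
\begin{align}
|\cC_k|&\leq2^{-k}\delta\qquad(0\leq k\leq n),\label{eq:budget}\\
|\E(Y)|-|\V(Y)|-\rk\cC&\leq\delta.\label{eq:betti}
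\end{align}
Its \textbf{energy} is
\[
\Psi(Y,\cC)=|\E(Y)|-141\,|\cC_0|-\sum_{k=1}^n\kappa_k|O_k(Y)|.
\]
A \textbf{$0$-gap} is a pair $(p,w)$, where $p$ is a path of length $L-140$ not lying on a member of $\cC_0$, and the label of $p$ followed by $w$ is a cyclic permutation of some $r_f$. The configuration is \textbf{$k$-closed} if it has no $j$-gaps for $0\leq j\leq k$.
\end{definition}

Every configuration is $(-1)$-closed. Proposition \ref{prop:tame} applies to the components of a $k$-closed configuration, and when $k\geq0$ the set $\cC_0$ contains all its $0$-cells. Conditions \eqref{eq:budget} and \eqref{eq:betti} imply
\begin{equation}\label{eq:euler}
|\E(Y)|-|\V(Y)|\leq3\delta.
\end{equation}
By \eqref{eq:sum}, the occupied pairs at a vertex have total weight at most $1/2$. As $|\V(Y)|\leq2|\E(Y)|$, the energy is at least $-141\delta$.

\begin{lemma}\label{lem:fold}
Let $(Y,\cC)$ satisfy the definition of a configuration, except that $Y$ need not be folded. Assume that distinct members of $\cC_0$ with the same label use distinct edges at each position. Then folding gives a configuration $(Y',\cC')$ with $\Psi(Y',\cC')\leq\Psi(Y,\cC)$.
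\end{lemma}

\begin{proof}
Let $F_0,F_1$ be the induced surjections on $0$-chains and $1$-chains. Their kernels have dimensions $v=|\V(Y)|-|\V(Y')|$ and $e=|\E(Y)|-|\E(Y')|$. Two identified vertices are joined by a path with freely trivial label, whose chain lies in $\ker F_1$. So $\partial\colon\ker F_1\to\ker F_0$ has dense image. It follows that $v\leq e$ and $\dim(\ker F_1\cap\ker\partial)=e-v$. Hence $\rk\cC'\geq\rk\cC-(e-v)$, which preserves \eqref{eq:betti}. Condition \eqref{eq:budget} is clearly preserved.

Let $\cA_h$ be the set of cells in $\cC_0'$ with at least $h$ preimages in $\cC_0$. By assumption, each edge on such a cell has at least $h$ preimages. Proposition \ref{prop:thin} gives
\[
|\cC_0|-|\cC_0'|=\sum_{h\geq2}|\cA_h|\leq\theta e.
\]
Occupied pairs map to occupied pairs, so $|O_k(Y)|-|O_k(Y')|\leq v\,\#\cH_k$. The change in energy is therefore at most $-e+141\theta e+v/2\leq0$.
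\end{proof}

\subsection{Nearly minimal configurations}

Suppose that configurations exist, and let $\Psi_{\inf}$ be the infimum of their energies. Put $\zeta=2^{-n-2}\delta$. A configuration is \textbf{nearly minimal} if its energy is at most $\Psi_{\inf}+\zeta$.

Deleting the vertices of degree one, with their edges, lowers the energy by at least half their measure. Indeed, after reduction, the loops of $\cC$ and the witnesses at the remaining vertices avoid them. So in a nearly minimal configuration these vertices have measure at most $2\zeta\leq\delta$. Call a vertex of degree at least three a \textbf{branch point}. By \eqref{eq:euler}, the integral of $\deg-2$ over the branch points is at most $7\delta$. Thus
\begin{equation}\label{eq:branch}
\text{the branch points have measure at most $7\delta$ and total degree at most $21\delta$.}
\end{equation}

\begin{lemma}\label{lem:slack}
Let $0\leq k\leq n$, and let $(Y,\cC)$ be nearly minimal and $(k-1)$-closed. After changing $\cC_1,\dots,\cC_k$, which does not affect the energy, we may assume that $|\cC_j|\leq2^{-j-1}\delta$ for $0\leq j\leq k$.
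\end{lemma}

\begin{proof}
We treat $j=0,\dots,k$ in turn. Put $m_0=284$, and call the members of $\cC_0$ the basic $0$-loops.

For $j\geq1$, the components of $Y$ are $(j-1)$-tame by Proposition \ref{prop:tame}. Each $j$-cell has finitely many occupied pairs, so we can choose the basic $j$-loops measurably. Replace $\cC_j$ by this family. Any $j$-loop differs from plus or minus the basic loop of its cell by a closed path with trivial label in $G_{j-1}$. By Proposition \ref{prop:tame}(ii) and induction, it is a combination of basic loops of rank at most $j$. So \eqref{eq:betti} still holds. It remains to bound $|\cC_j|$.

Write $\cC_j=\cC_j^{\mathrm{long}}\sqcup\cC_j^{\mathrm{short}}$, according to whether or not the loop contains an arc of length $m_j$. We first show that
\begin{equation}\label{eq:short}
|\cC_j^{\mathrm{short}}|\leq2^{-j-2}\delta.
\end{equation}
If $j=0$, each edge on such a loop lies on an arc of length at most $m_0$ issuing from a branch point. Proposition \ref{prop:thin} and \eqref{eq:branch} give $|\cC_0^{\mathrm{short}}|\leq\theta\cdot284\cdot21\delta\leq\delta/4$. If $j\geq1$, each such loop makes at least $\tau N/(2m_j)$ visits to branch points, with the constants of stage $j$. Lemma \ref{lem:cells}(ii), \eqref{eq:large} and \eqref{eq:kappa} give
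\[
|\cC_j^{\mathrm{short}}|\leq2\beta\cdot7\delta\cdot\frac{2m_j}{\tau N}\leq\frac{84\beta^2\iota\kappa_j}{\tau}\,\delta\leq2^{-j-2}\delta.
\]

Next let $\nu=|\cC_j^{\mathrm{long}}|$, and choose an arc of length $m_j$ in each of these loops. Each chosen arc is traversed once by its own loop and shares no edge with another basic $j$-loop. For $j\geq1$ this is Lemma \ref{lem:cells}(iii). For $j=0$ it holds because $Y$ is folded and a word of length $21$ occurs at most once in the relators. Basic loops of lower rank are shorter than $m_j$, so they also avoid the chosen arcs.

Delete the edges and interior vertices of the chosen arcs, and remove $\cC_j^{\mathrm{long}}$ from $\cC$. A path crossing a deleted arc can be rerouted around the rest of its loop, without changing its label in $G_j$. So the graph stays connected. Cyclically reduce the loops of rank greater than $j$ and reroute them in this way. Then $|\E|-|\V|$ drops by $\nu$, while $\rk\cC$ drops by at most $\nu$. Together with \eqref{eq:short}, this shows that the result is a configuration.

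Consider an occupied pair of rank $i$ at a surviving vertex. If $i>j$, it stays occupied, by rerouting. If $i<j$, it stays occupied, because its taut loop is shorter than $m_j$. If $i=j$, it stays occupied unless it belongs to a cell whose loop was cut, by Lemma \ref{lem:cells}(iii).

For each loop that was cut, we have removed $m_j$ edges and lost weight at most $m_j/2$ at deleted vertices. We have also lost $141$ if $j=0$, and at most $\kappa_j\beta\iota N$ if $j\geq1$, by Lemma \ref{lem:cells}(i). By the choice of $m_j$, the energy has dropped by at least $\nu$. Hence $\nu\leq\zeta$, and $|\cC_j|\leq2^{-j-2}\delta+\zeta\leq2^{-j-1}\delta$.
\end{proof}

\begin{lemma}\label{lem:saturate}
Let $0\leq k\leq n$. If there is a nearly minimal $(k-1)$-closed configuration, then there is a nearly minimal $k$-closed configuration.
\end{lemma}

\begin{proof}
Let $(Y_0,\cC^0)$ be given by Lemma \ref{lem:slack}. Suppose $(Y_i,\cC^i)$ is defined. Among its gaps of rank at most $k$, choose a maximal measurable set whose paths are pairwise vertex disjoint, and let $\nu_i$ be its measure. The number of gaps through a vertex is bounded independently of $i$. So such a set exists, and the measure of all gaps of rank at most $k$ is at most a fixed multiple of $\nu_i$.

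For each chosen $j$-gap $(p,w)$, attach the arc labelled $w$ and add the loop $pw$ to $\cC_j$. The map to $\Omega$ extends, since this loop has trivial label in $G_n$. Both $|\E|-|\V|$ and $\rk\cC$ increase by $\nu_i$, because each new loop has an edge used by no other loop. So \eqref{eq:betti} is preserved.

A $0$-gap adds $140$ edges and earns $141$. A $j$-gap with $j\geq1$ adds at most $\ell_j$ edges and earns at least $\ell_j+1$, by \eqref{eq:large}. Thus the energy drops by at least $\nu_i$. A new $0$-cell cannot use the same edge in the same position as an old member of $\cC_0$ with the same label, since its path $p$ would then lie on the old cell. As long as \eqref{eq:budget} holds, Lemma \ref{lem:fold} therefore gives a configuration $(Y_{i+1},\cC^{i+1})$ with
\[
\Psi(Y_{i+1},\cC^{i+1})\leq\Psi(Y_i,\cC^i)-\nu_i.
\]

Condition \eqref{eq:budget} does hold while the total measure of added loops is at most $2\zeta$, by Lemma \ref{lem:slack}. We claim that $\sum_i\nu_i\leq\zeta$. Otherwise, stop at the first step where the sum exceeds $\zeta$, and use only enough of the chosen gaps to make the sum lie in $(\zeta,2\zeta]$. This gives a configuration of energy less than $\Psi_{\inf}$, which is impossible.

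So the construction continues forever, and the added edges have finite total measure. Let $(Y,\cC)$ be the direct limit. It is connected and folded, and it satisfies \eqref{eq:budget}. Almost every fibre over $\Omega$ receives finitely many vertices and edges, so it eventually stabilizes. The maps $Y_i\to Y$ are thus bijective outside sets whose measure tends to zero. It follows that $|\V(Y_i)|\to|\V(Y)|$ and $|\E(Y_i)|\to|\E(Y)|$, and that
\[
\rk\cC\geq\rk\cC^i-o(1),\qquad|\cC_0|\geq|\cC^i_0|-o(1),\qquad|O_j(Y)|\geq|O_j(Y_i)|-o(1).
\]
Hence $(Y,\cC)$ is a nearly minimal configuration.

A gap of $(Y,\cC)$ lifts to a gap of $(Y_i,\cC^i)$ for all large $i$, because occupied pairs and members of $\cC_0^i$ persist in the limit. Since $\nu_i\to0$, Fatou's lemma shows that the gaps of rank at most $k$ in the limit form a null set.
\end{proof}

\begin{proposition}\label{prop:none}
For every $n$, there are no configurations.
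\end{proposition}

\begin{proof}
Otherwise, $n+1$ applications of Lemma \ref{lem:saturate} give an $n$-closed configuration $(Y,\cC)$. Let $Z$ be a component of $Y$, possibly with a hair attached. Two vertices of $Z$ with the same image in $\Omega$ are joined by a path whose label is trivial in $G_n$, because the action is free. By Proposition \ref{prop:tame}(i), they coincide.

As $Y$ is connected, we may therefore regard it as a subgraph of the Schreier graph, with vertex set $V\subseteq\Omega$ of positive measure. Moreover, no hair can end in $V$. Consequently, a path of the Schreier graph with both ends in $V$ lies in $Y$ whenever its label is straight or is a single letter. Indeed, the part of the path from its first edge outside $Y$ onwards would be a hair.

Let $u_1,u_2,\dots$ be the prefixes of an infinite straight word. They are distinct in $G_n$. By mixing, almost every $\omega$ satisfies $\omega u_i\in V$ for infinitely many $i$. For $\omega\in V$, the previous paragraph then gives $\omega u_i\in V$ for all $i$. Mixing now yields $\mu(V)=\mu(V)^2$, so $V=\Omega$. The statement about single letters shows that $Y$ contains every edge. Thus $|\E(Y)|-|\V(Y)|=\#S-1=3q+1$, contradicting \eqref{eq:euler}.
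\end{proof}

\subsection{Proof of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:tower}]
Choose $q$ so that $1+\delta\geq c$, and let $\Gamma$ be the direct limit of the groups $G_k$. At each stage, the first word of infinite order acquires finite order. So $\Gamma$ is a torsion group. The maps $\psi_k$ factor through $\Gamma$ and separate its elements, so $\Gamma$ is residually finite.

The map $\phi$ also factors through $\Gamma$. The normal subgroup $\gen A$ is infinite, since by \eqref{eq:gap} its image in the first copy of $B$ is nonamenable. It has infinite index, since $\Gamma/\gen A$ maps onto the second copy of $B$. Theorem \ref{thm:normal} gives $\cost(\Gamma)=1$.

Suppose $\cost^*(\Gamma)<1+\delta$. Take $n$ and maps $(\Omega_i,w_i)$ as in Lemma \ref{lem:semi}. Start with the vertex set $\Omega$, and join each $\omega\in\Omega_i$ to $\omega w_i$ by a new path labelled $w_i$. This is a connected measured graph with
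\[
|\E|-|\V|=\sum_i\mu(\Omega_i)-1<\delta.
\]
By Lemma \ref{lem:fold}, with $\cC$ empty, it folds to a configuration. This contradicts Proposition \ref{prop:none}, so $\cost^*(\Gamma)\geq1+\delta$. Applying Lemma \ref{lem:semi} to a constant sequence gives $\cost^*(G_n)\geq1+\delta$ in the same way.

Finally, $g_k$ has order exactly $N_k$ in $\Gamma$, and there are infinitely many choices of $N_k$ at each stage. We obtain continuum many distinct quotients of the free group on $S$. A countable group has only countably many markings by $S$, so these form continuum many isomorphism classes.
\end{proof}

\section{Burnside groups and questions}\label{sec:questions}

Donoso-Echenique and Silva \cite{DS} proved that free Burnside groups of large odd exponent have cost one, and left open the following.

\begin{question}
Does a free Burnside group of large odd exponent have fixed price?
\end{question}

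Theorem \ref{thm:main} shows that torsion alone does not force a positive answer. Our proof does not reach bounded exponent, because \eqref{eq:short} needs the exponent $N_k$ to be much larger than the number of relators of rank $k$ passing near a vertex. In a Burnside group the exponent is fixed, while the number of relators grows exponentially with the length of the period. One would need a version of Proposition \ref{prop:thin} that is uniform over all periods.

We obtained cheap actions from a normal subgroup, and we used the quotient $T$ both in Proposition \ref{prop:thin} and to control hairs. Neither is available in a simple group.

\begin{question}
Is there a simple torsion group without fixed price? Is there a Tarski monster without fixed price?
\end{question}

\end{document}
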